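\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\pr}{pr}

\title{The diagonal of O'Grady's tenfolds and the group $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any projective irreducible symplectic variety of type OG10. We construct on $X\times X$ a twisted reflexive sheaf of rank $27$ with structure group $E_6$, and we prove that in the Chow ring the diagonal is an explicit polynomial in its Chern classes. We also show that two of these classes generate the cohomology of $X$ through their K\"unneth components.
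\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, Chow groups and cohomology have rational coefficients. The Chow ring of an irreducible symplectic variety is expected to satisfy many more relations than that of a general variety. The best known prediction is the following \cite{Bea07, Voi08}.

\begin{conj*}[Beauville, Voisin]
On a projective irreducible symplectic variety, the cycle map is injective on the subalgebra generated by divisors and Chern classes.
\end{conj*}

Voisin proved this for Fano varieties of cubic fourfolds and for a range of Hilbert schemes \cite{Voi08}. Ferretti proved it for very general double EPW sextics \cite{Fer09}. Both proofs use a projective model, which the general member of a deformation type lacks. To treat a whole deformation type one needs a source of relations that survives every deformation. For the type $K3^{[n]}$ there is one \cite{Mar02, Mar20}.

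\begin{thm*}[Markman]
Let $M$ be a smooth projective moduli space of stable sheaves on a $K3$ surface, of dimension $2n\geq 4$. The diagonal of $M$ is a polynomial in the Chern classes of the relative $\sh{E}xt^1$ sheaf on $M\times M$, which has rank $2n-2$. This sheaf deforms, as a twisted reflexive sheaf, to the square of every manifold of type $K3^{[n]}$.
\end{thm*}

The formula gives generators for $H^*(M)$ \cite{Mar02} and the criterion of Marian and Zhao for rational equivalence of points \cite{MZ20}. The second Chern class of the sheaf represents the Beauville--Bogomolov form, and such a cycle is the starting point of the approach of Shen and Vial to the Chow ring \cite{SV16}.

We find the corresponding object for O'Grady's ten-dimensional type. Its rank is too large to force any Chern class to vanish. The relations come from its structure group instead.

For a twisted sheaf $\sh{V}$ of positive rank we put
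\[
\kappa(\sh{V})=\ch(\sh{V})\,e^{-c_1(\sh{V})/\operatorname{rk}\sh{V}}=\sum_k \frac{p_k}{k!}.
\]
We write $q_{12}\in H^2(X)\otimes H^2(X)$ for the inverse of the Beauville--Bogomolov form, and $\Delta$ for the diagonal.

\begin{thm}\label{main}
Let $X$ be a projective irreducible symplectic variety of type OG10. There is a twisted reflexive sheaf $\sh{V}$ of rank $27$ on $X\times X$ which is locally free, with structure group $E_6$, outside the union of $\Delta$ and a closed subset of dimension at most $8$. It has the following properties.
\begin{enumerate}[i)]
\item In cohomology, $p_2=-12\,q_{12}-2\,c_2(X)\otimes 1-2\otimes c_2(X)$.
\item In $CH^*(X\times X)$ we have $p_3=0$, $\ 12p_4=p_2^2$, $\ 24p_7=7p_2p_5$ and
\begin{equation}\label{diagonal}
N[\Delta]=p_{10}-\frac38\,p_2p_8+\frac{7}{144}\,p_2^2p_6-\frac{7}{40}\,p_5^2-\frac{7}{41472}\,p_2^5,
\end{equation}
where $N$ is an integer with $N\equiv 7!\pmod{10!}$. In particular $N\neq0$.
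\item The K\"unneth components of $p_2$ and $p_5$ generate the ring $H^*(X)$.
\end{enumerate}
\end{thm}

Adding copies of $\O_\Delta$ to $\sh{V}$ changes $N$ by multiples of $10!$. So the diagonal in \eqref{diagonal} is forced by the $E_6$-bundle, whichever extension across $\Delta$ one takes.

\begin{cor}\label{points}
Two points $x,y\in X$ are rationally equivalent if and only if the restrictions of $p_2,p_5,p_6,p_8,p_{10}$ to $\{x\}\times X$ and to $\{y\}\times X$ agree in $CH^*(X)$.
\end{cor}

We do not prove the Beauville--Voisin conjecture for the type OG10. Theorem \ref{main} supplies the analogue of Markman's input. To go further one would have to split the classes $p_k$ into K\"unneth components modulo rational equivalence.

The closest earlier results are the following. Floccari, Fu and Zhang \cite{FFZ21} studied the Chow motives of those tenfolds which resolve moduli spaces of sheaves. Hartlieb and Shah \cite{HS26} constructed hyperholomorphic bundles inducing derived equivalences between varieties of type OG10, and deduced the Lefschetz standard conjecture. The appearance of $E_6$ on a single intermediate Jacobian is due to Kr\"amer \cite{Kra16}, who found it as a Tannaka group attached to the Fano surface. Our sheaf is built from a spectral cover, an idea of Friedman, Morgan and Witten \cite{FMW99}, and is deformed by the method of \cite{Mar20}.

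\subsection{Intermediate Jacobian fibrations}\label{LSV}

Let $Y\subset\P^5$ be a very general cubic fourfold and $P$ the dual projective space. For $a\in P$ let $H_a$ be the hyperplane and $Y_a=Y\cap H_a$. Laza, Sacc\`a and Voisin \cite{LSV17} construct a variety of type OG10 with a Lagrangian fibration
\[
\pi\colon X\to P
\]
whose smooth fibres $X_a$ are the intermediate Jacobians of the smooth $Y_a$. Until Proposition \ref{deformation}, $X$ denotes this variety. We use the following facts from \cite{LSV17, Sac23}.

All fibres of $\pi$ are integral, and every $Y_a$ contains a line in its smooth locus. The zero section is regular; we denote it by $P\subset X$. It is disjoint from the critical locus $\Crit(\pi)$, which has codimension at least $2$. Over the locus where $Y_a$ has at most one node, the smooth locus of $\pi$ is a semiabelian scheme acting on $X$.

The space $\Pic(X)_\Q$ has basis $\eta,\theta$. Here $\eta$ is the hyperplane class of $P$, and $\theta$ is the symmetric relative principal polarization, normalized by $\theta|_P=0$. The orthogonal complement $T\subset H^2(X)$ has Hodge group $SO(T)$.

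Let $F$ be the variety of lines of $Y$, with tautological bundle $U$, and put $g=c_1(U^\vee)$, $c=c_2(U)$. We have
\[
g^4=108,\qquad g^2c=45,\qquad c^2=27,\qquad c_2(F)=5g^2-8c.
\]
If $Y_a$ is smooth, its Fano surface $S\subset F$ has class $c$ and cotangent bundle $U^\vee$. The Abel--Jacobi map embeds $S$ in $X_a$ with class $\theta^3/3!$, and $3\theta|_S=2g$ in cohomology \cite{CG72}.

\subsection{The cohomology of OG10}\label{OG10}

As a module over the Looijenga--Lunts--Verbitsky algebra, $H^*(X)=V_{(5)}\oplus V_{(2,2)}$ \cite{GKLR22}. The first summand is the subring generated by $H^2$. The second is generated, as a module over that subring, by its part of degree $6$, which is an irreducible representation of $\so(H^2)$. It follows that the odd cohomology vanishes and that $H^4=\Sym^2H^2$. If $q\in H^4(X)$ is the restriction of $q_{12}$ to $\Delta$, the $\so(H^2)$-invariants in $H^4$ and $H^8$ are spanned by $q$ and $q^2$.

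The Riemann--Roch polynomial is $\binom{(x,x)/2+6}{5}$ \cite{RO24}. Hence $\int x^{10}=945(x,x)^5$ and $\int c_2(X)x^8=5040(x,x)^4$. Since $b_2=24$, the first formula gives $\int qx^8=3360(x,x)^4$. It also gives $(\theta,\eta)=1$. As $P$ is Lagrangian, $c_2(X)|_P=-6\eta^2$. We conclude that
\begin{equation}\label{numbers}
c_2(X)=\tfrac32\,q,\qquad q|_P=-4\eta^2,\qquad \int_X q\,\theta^4\eta^4=768.
\end{equation}

\subsection{$E_6$-structures}

Our twisted sheaves are sheaves of weight one on $\mu_3$-gerbes. A gerbe has the same rational Chow ring and cohomology as its base, and $\kappa$ is unchanged by tensoring with a twisted line bundle.

A \emph{Cartan cubic} is the invariant cubic form of a $27$-dimensional irreducible representation of $E_6$. An \emph{$E_6$-structure} on a twisted bundle $\sh{V}$ of rank $27$ is a line subbundle of $\Sym^3\sh{V}^\vee$ spanned at each point by a Cartan cubic. Equivalently, it is a reduction of $\P(\sh{V})$ to the adjoint group $E_6^{ad}$. The quotient $PGL_{27}/E_6^{ad}$ is affine, so such a structure extends across any subset of codimension $2$ on which $\sh{V}$ is locally free.

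\begin{lemma}\label{invariants}
The power sums $p_k$ of the $27$ weights of $E_6$ satisfy $p_3=0$, $12p_4=p_2^2$ and $24p_7=7p_2p_5$, and they make the right hand side of \eqref{diagonal} vanish.
\end{lemma}

\begin{proof}
The Weyl invariants are freely generated by $p_2,p_5,p_6,p_8,p_9,p_{12}$ \cite{Cox51}. So identities of this shape exist, and we only need their coefficients. Evaluate at the sums of one, two and three orthogonal coroots, and at three times a minuscule coweight:
\[
\begin{array}{l|rrrrr}
\text{weights}&p_2&p_5&p_6&p_8&p_{10}\\ \hline
(\pm1)^6,\,0^{15}&12&0&12&12&12\\
(\pm2),\,(\pm1)^8,\,0^9&24&0&144&528&2064\\
(\pm2)^3,\,(\pm1)^6,\,0^9&36&0&396&1548&6156\\
4,\,(-2)^{10},\,1^{16}&72&720&4752&68112&1058832
\end{array}
\]
The resulting linear system for the four coefficients in degree $10$ is nonsingular, and its solution is the one in \eqref{diagonal}. In the last row $p_4=432$ and $p_7=15120$, which gives the other two coefficients.
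\end{proof}

\subsection{Plan of the paper}

Two general points $x\in X_a$, $y\in X_b$ determine the cubic surface $Y_a\cap Y_b$. The fibre of $\sh{V}$ at $(x,y)$ will be a sum of $27$ one-dimensional spaces, one for each line of this surface. In Section \ref{lines} we write down a canonical Cartan cubic attached to a cubic surface, and in Section \ref{definition} we use it to define $\sh{V}$.

In Section \ref{cohomology} we compute $p_2$, and we find the number $7!$ on a subvariety meeting $\Delta$ once. The value of $p_2$ allows us, in Section \ref{deformation argument}, to deform $\sh{V}$ along twistor lines and to bound its singular locus. Section \ref{conclusion} finishes the proof.

\section{A cubic form on the $27$ lines}\label{lines}

Let $\Sigma$ be a smooth cubic surface. Take one variable for each line, and consider cubic forms
\[
C=\sum_\Pi\gamma_\Pi\, x_{\ell_1}x_{\ell_2}x_{\ell_3},\qquad \gamma_\Pi\neq0,
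\]
where $\Pi=\{\ell_1,\ell_2,\ell_3\}$ runs over the $45$ tritangent planes. Given a double-six $(a_i,b_i)$, with residual lines $c_{ij}$, call the corresponding variables $x_i,y_i,z_{ij}$. Then
\[
C=\sum_{i\neq j}\gamma_{ij}\,x_iy_jz_{ij}+(\text{$15$ terms in the $z_{ij}$}).
\]
We say that $C$ is \emph{admissible} if, for every double-six and all distinct $i,j,k$,
\begin{equation}\label{grid}
\gamma_{ij}\gamma_{jk}\gamma_{ki}=-\gamma_{ji}\gamma_{kj}\gamma_{ik}.
\end{equation}
The two sides involve the same nine lines, so the condition is unchanged by rescaling the variables.

\begin{lemma}\label{cartan}
An admissible form is a Cartan cubic.
\end{lemma}

\begin{proof}
Let $\mathfrak g\subset\mathfrak{gl}_{27}$ be the annihilator of $C$. Its diagonal part $\mathfrak t$ consists of the functions on the lines with sum zero on each tritangent plane. Such a function is an eigenvector of the incidence graph for the eigenvalue $-5$, which has multiplicity $6$. So $\mathfrak t$ is the space of linear forms on $\Pic\Sigma$ vanishing on $K_\Sigma$, and it acts with the $27$ weights of $E_6$.

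For a double-six, the derivation $\sum t_ix_i\,\partial/\partial y_i$ kills $C$ exactly when $t_j/t_i=-\gamma_{ji}/\gamma_{ij}$ for all $i\neq j$. By \eqref{grid} this has a solution with all $t_i\neq0$. We get an element of $\mathfrak g$ for each of the $72$ roots. These elements connect all the weight lines, so $\mathfrak g$ acts irreducibly. It contains no scalars, hence is semisimple, with Cartan subalgebra $\mathfrak t$. A root system of rank $6$ has at most $72$ roots, so $\mathfrak g=\mathfrak e_6$.
\end{proof}

Next let $\Sigma_t$ be a family over a disc, meeting the discriminant transversally at a surface $\Sigma_0$ with one node. Its space of lines consists of $15$ discs with coordinate $t$ and $6$ discs with coordinate $\tau=\sqrt t$. The latter give a double-six with $b_i(\tau)=a_i(-\tau)$. Trivialize a line bundle on this space. A section of its direct image then has components
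\[
x_i=u_i+\tau v_i,\qquad y_i=u_i-\tau v_i,\qquad z_{ij},
\]
and $u_i,v_i,z_{ij}$ are coordinates on the direct image.

\begin{lemma}\label{nodal}
Let $C_t$, $t\neq0$, be a single-valued holomorphic family of admissible forms on this direct image. Assume that each $\gamma_{ij}$ has a simple pole in $\tau$ and that the other $15$ coefficients are units. Then $C_t$ extends to $t=0$ as a Cartan cubic. The same holds with holomorphic parameters.
\end{lemma}

\begin{proof}
Write $\gamma_{ij}=w_{ij}(\tau)/\tau$. Single-valuedness says $w_{ji}(\tau)=-w_{ij}(-\tau)$. By \eqref{grid} the ratios $w_{ij}(-\tau)/w_{ij}(\tau)$ form a multiplicative cocycle in $i,j$. Changing the trivialization on the $j$-th disc by $w_{1j}$, for $j>1$, makes this cocycle trivial. Now $w_{ij}=-w_{ji}$ is a unit depending only on $t$, and
\[
\sum_{i\neq j}\gamma_{ij}\,x_iy_jz_{ij}=\sum_{i\neq j}2w_{ij}\,v_iu_jz_{ij}.
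\]
So $C_t$ extends. In the variables $v_i,u_i,z_{ij}$ its $45$ coefficients are units. They are obtained from the old ones by rescaling the $x_i$ by $2\tau$, so they are admissible for $t\neq0$, hence for $t=0$. Apply Lemma \ref{cartan}.
\end{proof}

\begin{prop}\label{canonical}
The space $\bigoplus_{\ell\subset\Sigma}\det U_\ell^\vee$ carries an admissible form, canonical up to a scalar and regular in families of smooth surfaces. Near a one-nodal surface it satisfies the hypotheses of Lemma \ref{nodal}.
\end{prop}

\begin{proof}
Write $\Sigma=\{f=0\}\subset\P(E)$ and fix a volume form on $E$. Suppose that $\Pi$ is a triangle, with vertices $e_1,e_2,e_3$, and complete these by $n$ to a basis of volume $1$. In the dual coordinates $f=\mu\, \xi_1\xi_2\xi_3+\xi_4Q$. Put
\[
\gamma_\Pi=\frac{(e_1\wedge e_2)\otimes(e_2\wedge e_3)\otimes(e_3\wedge e_1)}{\mu^3\,Q(e_1)Q(e_2)Q(e_3)}\ \in\ \bigotimes_{\ell\in\Pi}\det U_\ell .
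\]
Adding a multiple of $e_i$ to $n$ changes nothing. Replacing $(e_1,n)$ by $(\lambda e_1,n/\lambda)$ multiplies numerator and denominator by $\lambda^2$. Exchanging two vertices and replacing $n$ by $-n$ multiplies both by $-1$. So $\gamma_\Pi$ is well defined. Rescaling $f$ or the volume form multiplies all the $\gamma_\Pi$ by the same constant.

Let $j_\ell\in(\det U_\ell^\vee)^{\otimes2}$ be the determinant of
\[
(E/U_\ell)\otimes U_\ell^\vee\to\Sym^3U_\ell^\vee,\qquad v\otimes\xi\mapsto\xi\,\partial_vf .
\]
This is the Jacobian of the covering by the $27$ lines. It is nonzero on smooth surfaces and has a simple zero on each of the six ramified discs above. On $e_1\wedge e_2$ its value is the resultant $\pm\mu^2Q(e_1)Q(e_2)$. Therefore
\begin{equation}\label{square}
\gamma_\Pi^2\,j_{\ell_1}j_{\ell_2}j_{\ell_3}=\pm1 .
\end{equation}
Hence $\gamma_\Pi$ extends, regular and nonzero, to planes of three concurrent lines. Equation \eqref{square} also gives the required orders at a nodal surface.

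Finally, \eqref{square} shows that the ratio $\gamma_{ij}\gamma_{jk}\gamma_{ki}/\gamma_{ji}\gamma_{kj}\gamma_{ik}$ is a root of unity, hence locally constant. Monodromy is transitive on double-sixes, so we can compute it for the vanishing double-six of a nodal degeneration. There $w_{ji}(0)=-w_{ij}(0)$, so the ratio is $-1$.
\end{proof}

\section{Definition of the sheaf $\sh{V}$}\label{definition}

Let $\sh{F}=\{(\ell,a)\mid \ell\subset Y_a\}\subset F\times P$. It is a $\P^3$-bundle over $F$. Over the smooth sections $Y_a$ we have the map
\[
s\colon\sh{F}\dashrightarrow X,\qquad s(\ell,a)=\AJ(3\ell-H^2),
\]
where $H^2$ is a plane section of $Y_a$.

Let $W\subset X\times_P\sh{F}$ be the open set of pairs $(x,\ell)$ such that $x\notin\Crit(\pi)$ or $\ell\cap\Sing Y_{\pi(x)}=\emptyset$. At such a point one of the two maps to $P$ is smooth, so $W$ is smooth. The fibres of $W\to\sh{F}$ are integral. Hence a line bundle on the generic fibre, trivialized at the origin, extends uniquely to a line bundle on $W$ trivialized along the zero section. We apply this to the Poincar\'e bundle $\sh{P}$ and obtain
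\[
\sh{M}=\sh{P}(x,s(\ell))\in\Pic W,\qquad \xi=\tfrac13c_1(\sh{M}).
\]

\'Etale locally on $P$, choose a line $\ell_0$ in the smooth locus of $Y_a$. The cube of $\sh{P}(x,\AJ(\ell-\ell_0))$ differs from $\sh{M}$ by $\sh{P}(x,s(\ell_0))$, which is pulled back from $X$. Another choice of $\ell_0$ also changes this bundle by a pull-back from $X$. Extracting cube roots locally on $X$, we get a cube root $\sh{L}$ of $\sh{M}$, twisted by a $\mu_3$-gerbe on $X$.

The smooth irreducible variety $\sh{F}\times_F\sh{F}$ has a map $r$ to $P\times P$. Its fibre over $(a,b)$ is the scheme of lines of $\Sigma_{ab}=Y_a\cap Y_b$. A cubic surface with infinitely many lines is a cone or is not normal, and these form a set of codimension $6$. So $r$ is finite and flat of degree $27$ over an open set $B$ whose complement is the union of the diagonal and a set of dimension at most $4$.

Writing $a=\pi(x)$ and $b=\pi(y)$, let $\Omega\subset X\times X$ be the complement of the closed sets
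\begin{align*}
D_0&=\{(a,b)\notin B\},\\
D_1&=\{x\in\Crit(\pi),\ H_b\cap\Sing Y_a\neq\emptyset\},\\
D_2&=\{y\in\Crit(\pi),\ H_a\cap\Sing Y_b\neq\emptyset\}.
\end{align*}
These have codimension at least $3$. Let $\rho\colon\widetilde\Omega\to\Omega$ be the base change of $r$. It has two maps to $W$, and we indicate pull-backs by subscripts. Define
\[
\sh{V}|_\Omega=\rho_*\big(\sh{L}_1\otimes\sh{L}_2^{-1}\otimes\det U^\vee\big).
\]
This is a twisted bundle of rank $27$. We let $\sh{V}$ be its reflexive extension to $X\times X$.

\begin{prop}\label{structure}
The sheaf $\sh{V}$ has an $E_6$-structure wherever it is locally free.
\end{prop}

\begin{proof}
Suppose first that $Y_a$, $Y_b$ and $\Sigma_{ab}$ are smooth. The three lines of a tritangent plane add up to $H^2$, so the product of the corresponding three bundles $\sh{L}$ is canonically trivial. The two resulting trivializations of the product over the nine lines in \eqref{grid} agree, because a rigidified line bundle on an abelian variety has no automorphisms. So the form of Proposition \ref{canonical} defines an admissible form on $\sh{V}$, up to a scalar.

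It remains to extend it in codimension one. Where $Y_a$ or $Y_b$ is singular and $\Sigma_{ab}$ is smooth, $r$ is \'etale, and the trivializations extend because the fibres of $\pi$ are integral. At a general point where $\Sigma_{ab}$ is singular, it has one node, while $Y_a$ and $Y_b$ are smooth. There the trivializations are regular in $\tau$, and Lemma \ref{nodal} applies.
\end{proof}

\section{Cohomology computations}\label{cohomology}

\subsection{A transverse slice}

Fix a very general $a\in P$. Put $J=X_a$, and let $S$ be the Fano surface of $Y_a$. The subvariety $J\times P\subset X\times X$ meets $\Delta$ transversally in one point. Let $I\subset S\times P$ be the incidence variety, which is the zero scheme of a regular section of $U^\vee(\eta)$. Consider on $J\times P$ the complex
\[
\sh{W}=R\pr_{J\times P*}\big(\sh{L}\otimes\det U^\vee\otimes\O_I\big).
\]
The gerbe is trivial here, as a Brauer class.

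\begin{lemma}\label{slice}
The complex $\sh{W}$ is a vector bundle outside a finite set, and it agrees with $\sh{V}$ outside $J\times\{a\}$. In $CH^*(J\times P)$ we have
\begin{equation}\label{slice chow}
\kappa(\sh{W})=\pr_*\Big(e^{\xi}\Big[c+g\sinh\eta+\Big(2+\frac{g^2+c}{6}\Big)(\cosh\eta-1)\Big]\Big).
\end{equation}
In cohomology
\begin{equation}\label{slice cohomology}
\kappa(\sh{W})=15+12\cosh\eta-6\theta\sinh\eta+\theta^2(\cosh\eta-1),
\end{equation}
and the right hand side of \eqref{diagonal}, evaluated on $\sh{W}$, has degree $7!$.
\end{lemma}

\begin{proof}
Outside $J\times\{a\}$ the slice lies in $\Omega$, and base change applies. The Koszul resolution of $\O_I$ gives for $\det U^\vee\otimes\O_I(\eta)$ the complex
\[
\O_S(-\eta)\to\Omega^1_S\to K_S(\eta).
\]
Its differentials vanish over $a$. So $\sh{W}$ is a bundle at $(x,a)$ if $H^i(S,\Omega^j_S\otimes\sh{L}_x)=0$ for $i+j\neq2$. By Hodge symmetry and Serre duality it suffices that $x\neq0$ and $H^1(S,\sh{L}_x^{\pm1})=0$. By \cite{GL87, GL91} the exceptions form a finite union of translates of proper abelian subvarieties. As $J$ is simple, they are finite in number.

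If $x_1,x_2$ are the Chern roots of $\Omega_S^1$, the Chern character of the Koszul complex times the Todd class of $S$ is
\[
\prod_{i=1}^2\Big(x_i\cosh\frac\eta2+\Big(2+\frac{x_i^2}{6}\Big)\sinh\frac\eta2\Big).
\]
This is the bracket in \eqref{slice chow}. The term $\pr_*(\xi c)$ of degree one vanishes, since the values of $s$ on the $27$ lines of a cubic surface add up to zero. So Grothendieck--Riemann--Roch gives \eqref{slice chow}.

The surface $S$ has class $\theta^3/3!$ in $J$, and the curve $g$ has class $6\theta^4/4!$. Their Fourier transforms are $\pr_*(\xi^4/4!)=\theta^2/2$ and $\pr_*(g\xi^2/2)=-6\theta$. Together with $g^2=45$ and $c=27$ on $S$, this gives \eqref{slice cohomology}.

Since $\eta^6=0$, we read off that $p_5=p_8=p_{10}=0$, that $p_2=12\eta(\eta-\theta)$, and that $p_6$ is divisible by $\eta^4$. Only the last term of \eqref{diagonal} survives, and it equals $\frac{7}{41472}\cdot12^5\cdot5!=5040$.
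\end{proof}

\subsection{The class $p_2$}

The virtual tangent bundle of $r$ is $T_r=T_F-U^\vee(\eta_1)-U^\vee(\eta_2)$. Thus $c_1(T_r)=-2(g+\eta_1+\eta_2)$ and
\[
\ch_2(T_r)=-6g^2+10c-g(\eta_1+\eta_2)-\eta_1^2-\eta_2^2 .
\]
Multiplying by $\prod_i(c+g\eta_i+\eta_i^2)$ and integrating over $F$, we get
\[
r_*\ch_2(T_r)=-72(\eta_1^2+4\eta_1\eta_2+\eta_2^2).
\]
The divisor classes $\rho_*\xi_i$ are homologically trivial on $X_a\times X_b$ and on $P\times P$, so they vanish. Grothendieck--Riemann--Roch for $\rho$ now gives, in $H^4(\Omega)=H^4(X\times X)$,
\begin{equation}\label{GRR}
p_2=\rho_*(\xi_1-\xi_2)^2+12(\eta_1^2+4\eta_1\eta_2+\eta_2^2).
\end{equation}

\begin{lemma}\label{shape}
There are rational numbers $u,v,w,w'$ such that
\[
p_2=u(q_1+q_2)+v\,q_{12}+w(\eta_1^2+\eta_2^2)+w'\eta_1\eta_2 .
\]
\end{lemma}

\begin{proof}
The class $p_2$ is a Hodge class, symmetric in the two factors. So it has the stated form up to a combination of
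\begin{equation}\label{extra}
\theta_1^2+\theta_2^2,\qquad \theta_1\eta_1+\theta_2\eta_2,\qquad \theta_1\theta_2,\qquad \theta_1\eta_2+\eta_1\theta_2 .
\end{equation}
The construction spreads out over a Zariski open set of cubics, and the coefficients are constant on it. That set contains a cubic with a nonzero primitive Hodge class. For this cubic $\pi$ has a rational section of infinite order \cite{Sac23}. Translation by it is a birational map $\phi$ of $X$, and it is an automorphism of $X^\circ=\pi^{-1}(P^\circ)$ for an open set $P^\circ$ with complement of codimension at least $2$.

On $H^2(X)$ the map $\phi^*$ is an isometry fixing $\eta$. The class $\phi^*\theta-\theta$ is orthogonal to $\eta$ and is not torsion on the generic fibre. So it equals $t+k\eta$ with $0\neq t\in T$.

On the other hand, $\phi^*\xi-\xi$ is trivial on the generic fibre of $W\to\sh{F}$. Hence it comes from $\Pic(\sh{F})_\Q=\Pic(F)_\Q\oplus\Q\eta$. Classes from $F$ cancel in $\xi_1-\xi_2$, so $\phi\times\phi$ changes $\xi_1-\xi_2$ by a multiple of $\eta_1-\eta_2$. It therefore fixes $\kappa(\sh{V})$ on $\Omega\cap(X^\circ\times X^\circ)$. The kernel of the restriction of $H^4$ to this open set lies in $\langle\eta_1^2,\eta_2^2\rangle$, since the fibres of $\pi$ are integral. Comparing the terms which are quadratic and linear in $t$ shows that the coefficients of \eqref{extra} vanish.
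\end{proof}

\begin{lemma}\label{height}
We have $s^*\theta=6(g+\eta)$ in $\Pic(\sh{F})_\Q$.
\end{lemma}

\begin{proof}
The group is spanned by $g$ and $\eta$. On a Fano surface, $s$ is three times an Abel--Jacobi embedding, so $s^*\theta=9\cdot\frac23g=6g$ there.

The coefficient of $\eta$ is the degree of $s^*\theta$ on a general pencil $\lambda\subset P$ of hyperplanes containing a fixed general line $\ell$. This is a Lefschetz pencil with smooth base $\Sigma$. By a homotopy we can make $s|_\lambda$ zero near the singular fibres. Over the remaining fibres $\theta$ is represented by the flat translation-invariant $2$-form. So the degree, which is a N\'eron--Tate height and hence nonnegative, is half the absolute value of the cup square of the class of the normal function $s$.

That class is the Leray component of the surface $(3\ell-H)\times\lambda$ in the exceptional divisor $\Sigma\times\lambda$ of the blow-up of $Y$ along $\Sigma$ \cite{Zuc76}. This surface is homologically trivial on the fibres, so the cup square is, up to sign, its self-intersection $-(3\ell-H)^2_\Sigma=12$. The degree is therefore $6$.
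\end{proof}

\begin{prop}\label{p2}
We have $p_2=-12q_{12}-3(q_1+q_2)$.
\end{prop}

\begin{proof}
On the slice $J\times P$ the class $q_{12}$ restricts to $\theta\eta$, and the other terms of Lemma \ref{shape} restrict to multiples of $\eta^2$. So \eqref{slice cohomology} gives $v=-12$.

Take a general line $\lambda\subset P$ and a general point $b$ of the zero section. Then $X_\lambda\times\{b\}\subset\Omega$. Let $C\subset\sh{F}$ be the smooth curve of pairs $(\ell,a)$ with $a\in\lambda$ and $\ell\subset\Sigma_{ab}$. It is \'etale over the points of $\lambda$ with singular fibre, so $X_C=X\times_PC$ is smooth. By \eqref{numbers} and \eqref{GRR},
\[
768\,u=\int_{X_C}\xi^2\theta^4 .
\]
On $C$ we have $\deg g=45$ and $\deg\eta=27$. By Lemma \ref{height}, $e=\deg_C s^*\theta=432$.

Translation by $ms$ is an automorphism of $X_C$. It carries $\theta$ to $\theta\pm3m\xi+m^2e[\text{fibre}]$, as one checks on the generic fibre and on the zero section. The sixth power of this class is independent of $m$. Its coefficient of $m^2$ gives
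\[
15\cdot9\int_{X_C}\xi^2\theta^4+6\cdot5!\,e=0 .
\]
So the integral is $-2304$, and $u=-3$.

Finally we restrict to $P\times P$, where $\xi_1=\xi_2=0$. By \eqref{numbers} and \eqref{GRR} we get $-4u+w=12$ and $-4v+w'=48$. Hence $w=w'=0$.
\end{proof}

\subsection{The class $p_5$}

\begin{lemma}\label{p5}
Let $\Pi\subset P\subset X$ be a plane, and $z=\pr_{1*}(p_5|_{X\times\Pi})\in CH^3(X)$. The cohomology class of $z$ does not lie in $\Sym^3H^2(X)$.
\end{lemma}

\begin{proof}
We shall see in Proposition \ref{singular}, whose proof does not use this lemma, that $\sh{V}$ is locally free along $J\times P$ outside one point. By Lemma \ref{slice} and Hartogs' theorem it agrees with $\sh{W}$ outside a finite set. So \eqref{slice chow} gives
\[
z|_J=\pr_*\big(\xi^5+\tfrac53\,\xi^3(g^2+c)\big).
\]
The second term is a combination of cubes of algebraically trivial divisors, so its Abel--Jacobi invariant vanishes. The first is a nonzero multiple of the Fourier transform of the Beauville component $[S]_{(1)}$, for a suitable translate of $S\subset J$. Twice that component has the same Abel--Jacobi invariant as $S-(-S)$, and Collino, Naranjo and Pirola proved that this invariant is not torsion \cite{CNP12}. Thus $z|_J$ is homologically trivial, with nontorsion Abel--Jacobi invariant.

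Suppose that $[z]\in\Sym^3H^2(X)$. Being a Hodge class, it is the class of a polynomial $z'$ in $\theta$, $\eta$ and $c_2(X)$. The cycle $z'|_J$ is a multiple of $\theta^3$ and is homologically trivial, so it vanishes. Since $H^5(X)=0$, the cycle $z-z'$ is trivial in rational Deligne cohomology. Then so is its restriction $z|_J$, a contradiction.
\end{proof}

\section{The deformation argument}\label{deformation argument}

Fix an ample class $h$ on $X$. For real $m>0$ put $\omega=h+m\eta$, and give $X\times X$ the K\"ahler class $\omega_1+\omega_2$. Let $\sh{A}=\sh{E}nd(\sh{V})$. This is an untwisted reflexive sheaf.

\begin{lemma}\label{stable}
For $m\gg0$ the sheaf $\sh{V}$ is slope stable, and $\sh{A}$ is polystable.
\end{lemma}

\begin{proof}
Let $\sh{U}\subset\sh{V}$ be a proper nonzero saturated subsheaf. We must show that $\sh{H}=\sh{H}om(\sh{V}/\sh{U},\sh{U})\subset\sh{A}$ has negative degree. The degree is a polynomial in $m$, with coefficients
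\[
\binom{19}{k}\,c_1(\sh{H})\,(\eta_1+\eta_2)^k(h_1+h_2)^{19-k},\qquad 0\leq k\leq10 .
\]
These are bounded above independently of $\sh{U}$, because $\sh{A}$ embeds in a sum of line bundles and $\eta$ is nef.

On the geometric generic fibre of $\pi\times\pi$, the bundle $\sh{V}$ is a sum of $27$ distinct line bundles of degree zero. They are permuted transitively by the Galois group, since $\sh{F}\times_F\sh{F}$ is irreducible. A saturated subsheaf of nonnegative degree is a partial sum of them, so it cannot be both proper and Galois invariant. Hence the leading coefficient is a negative integer, and stability follows. The endomorphism sheaf of a stable twisted reflexive sheaf is polystable \cite[\S6]{Mar20}.
\end{proof}

We use the following result; see \cite[\S3]{Ver99} and \cite[\S6]{Mar20}.

\begin{thm*}[Verbitsky]
Let $M$ be a compact hyperk\"ahler manifold, and $\sh{A}$ a polystable reflexive sheaf with $c_1=0$ and with $SU(2)$-invariant $c_2$. Then the set $Z$ where $\sh{A}$ is not locally free is trianalytic. For every induced complex structure, the Hermite--Einstein connection on $M\setminus Z$ defines a holomorphic bundle, which extends to a polystable reflexive sheaf. Holomorphic maps between tensor powers of $\sh{A}$ are parallel.
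\end{thm*}

We have $c_2(\sh{A})=-27p_2$. By Proposition \ref{p2} this class is invariant under the diagonal action of $\so(H^2)$. So the theorem applies to the product metric on $X\times X$, for every $m\gg0$.

A rational class which is $SU(2)$-invariant for all these metrics is invariant under $\so(H^2)$. Indeed, if $\sigma$ is the symplectic form, its stabilizer contains $\so(T)$, $\sigma\wedge h$ and $\sigma\wedge\eta$, and these generate $\so(H^2)$. In the same way, for irrational $m$, a very general induced complex structure has Hodge group $SO(H^2)$ on $H^2$.

\begin{prop}\label{singular}
Let $Z\neq\Delta$ be an irreducible component of the locus where $\sh{V}$ is not locally free. Then $\dim Z\leq8$, and $Z$ does not meet the slice $J\times P$.
\end{prop}

\begin{proof}
The sheaves $\sh{V}$ and $\sh{A}$ are locally free at the same points. So $Z$ is trianalytic for all $m\gg0$, and so are its two projections. Their dimensions are even and their classes are $\so(H^2)$-invariant. Moreover $Z$ lies in one of $D_0,D_1,D_2$.

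Suppose that $Z\subset D_1$, and put $Z_1=\pr_1(Z)\subset\Crit(\pi)$. If $Z_1$ had dimension $8$ or $6$, its class would be a nonzero multiple of $q$ or $q^2$. By \eqref{numbers} it would then meet $P$, which is impossible.

To exclude dimensions $2$ and $4$ we argue as in \cite{SoV15}. The normalization of $Z_1$ is a hyperk\"ahler manifold \cite{Ver97}, so a finite cover of it is a product of a torus and of irreducible symplectic manifolds. For a very general induced complex structure, the irreducible Hodge structure $H^2(X)$ embeds in the second cohomology of one factor. But an irreducible symplectic manifold of dimension at most $4$ has $b_2\leq23$ \cite{Gua01}, and the Hodge group of a torus of dimension at most $4$ cannot surject onto $SO(24)$.

So $Z_1$ is a point. By the definition of $D_1$ we have $\pr_2(Z)\neq X$, and hence $\dim Z\leq8$. The case $Z\subset D_2$ is symmetric. Neither $D_1$ nor $D_2$ meets the slice.

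Suppose now that $Z\subset D_0$, with $\dim Z=2k$. By invariance, $\int_Z(x_1+x_2)^{2k}$ is a positive multiple of $(x,x)^k$ for $x\in H^2(X)$. For $x=h+m\eta$ this has degree $k$ in $m$. So the image of $Z$ in $P\times P$ has dimension $k$. If $k\leq4$ we are done, as $a$ is general.

Otherwise $k=5$ and the image is the diagonal. Then $(\eta_1-\eta_2)[Z]=0$, and by invariance $(x_1-x_2)[Z]=0$ for all $x$. Taking $x=h$ shows that both projections of $Z$ are dominant. The normalization of $Z$ is smooth with trivial canonical bundle, so it is \'etale over $X$, hence isomorphic to $X$. Thus $Z$ is the graph of an automorphism acting trivially on $H^2(X)$. Such an automorphism is the identity \cite{MW17}, contrary to $Z\neq\Delta$.
\end{proof}

From now on we write $X_0$, $\sh{V}_0$ and $\sh{A}_0$ for the objects studied so far. We let $Z_0$ be the union of $\Delta$ and the singular locus of $\sh{V}_0$.

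\begin{prop}\label{deformation}
Let $X$ be any manifold of type OG10. There are a diffeomorphism $X\cong X_0$ inducing a parallel transport operator, an analytic subset $Z\subset X\times X$ contained in $Z_0$, and a holomorphic principal $E_6^{ad}$-bundle on the complement of $Z$. Outside $Z_0$, this bundle is differentiably isomorphic to the one defined by $\sh{V}_0$.
\end{prop}

\begin{proof}
The $E_6$-structure gives a sheaf of Lie subalgebras $\mathfrak e\subset\sh{A}_0$. It is a direct summand, by means of the trace form. The multiplication of $\sh{A}_0$ and the projector onto $\mathfrak e$ are holomorphic, hence parallel. The group of automorphisms of the matrix algebra preserving $\mathfrak e_6$ is $E_6^{ad}$. So the connection comes from a principal $E_6^{ad}$-connection, and the principal bundle is holomorphic for every induced complex structure.

For irrational $m$ this twistor line contains a manifold with trivial Picard group. That manifold can be joined to $X$ by a chain of twistor lines whose junction points all have trivial Picard group; see \cite{Huy12} and \cite[\S6]{Mar20}. On the square of a junction point all slopes vanish, so polystability does not depend on the K\"ahler class. The class $c_2$ is determined outside $Z_0$, so it remains $\so(H^2)$-invariant. We can therefore repeat the argument along each line of the chain. The singular set does not grow at any step.
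\end{proof}

\section{Conclusion of the proof}\label{conclusion}

Let $X$ be projective of type OG10, and take the principal bundle of Proposition \ref{deformation}. By Proposition \ref{singular}, the components of $Z$ which are not contained in $\Delta$ have dimension at most $8$.

The lifts of the bundle to the simply connected group form a $\mu_3$-gerbe, which extends uniquely across $Z$. The representation of dimension $27$ gives a twisted bundle on it. Since $Z$ has codimension at least $3$, this extends to a twisted reflexive sheaf $\sh{V}$ on $X\times X$. The sheaf and its $E_6$-structure are algebraic by GAGA. On $X_0$ this recipe returns $\sh{V}_0$ up to a twisted line bundle, which does not affect the $p_k$.

The restriction of $H^{2k}(X\times X)$ to the complement of $Z_0$ is injective for $k\leq9$. In this range the cohomology classes $p_k$ are therefore those of $\sh{V}_0$. Statement i) follows from Proposition \ref{p2} and \eqref{numbers}.

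By the splitting principle, applied to the bundle of Borel subgroups, the identities of Lemma \ref{invariants} hold in the Chow ring of the complement of $Z$. The localization sequence extends those of degree $3$, $4$ and $7$ to $X\times X$. In degree $10$ it gives \eqref{diagonal} for some $N\in\Q$, which we can compute in cohomology.

First take $X=X_0$ and restrict \eqref{diagonal} to $J\times P$. By Lemma \ref{slice}, Proposition \ref{singular} and Hartogs' theorem, the derived restriction of $\sh{V}_0$ agrees with $\sh{W}$ outside a finite set. So their classes $p_k$ agree for $k\leq9$, and the degrees of their classes $p_{10}$ differ by an integer multiple of $10!$. As $\Delta\cdot(J\times P)=1$, Lemma \ref{slice} gives $N\in7!+10!\,\Z$.

For general $X$, resolve $\sh{V}$ and $\sh{V}_0$ by twisted bundles. This gives two classes in the topological $K$-theory of the same gerbe, identified outside $Z_0$. Their difference comes from $K$-theory with support in $Z_0$. Its Chern character in degree $20$ is thus a multiple of $[\Delta]$. The multiple can be computed on a small ball transverse to $\Delta$ at a general point. There the gerbe is trivial, so the multiple is an integer by Bott's integrality theorem. Hence $N$ is unchanged modulo $10!$, and ii) is proved.

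It is enough to prove iii) on $X_0$. By i), the K\"unneth components of $p_2$ span $H^2$. The class $p_5$ is a Hodge class for every induced complex structure and every $m\gg0$, so it is $\so(H^2)$-invariant. Its K\"unneth components in $H^6$ therefore span a subrepresentation. By Lemma \ref{p5} this is not contained in $\Sym^3H^2$, so it surjects onto the irreducible quotient $H^6/\Sym^3H^2$. By Subsection \ref{OG10}, the ring $H^*(X)$ is generated by $H^2$ and $H^6$. This proves Theorem \ref{main}.

Finally, restricting \eqref{diagonal} to $\{x\}\times X$ expresses $N[x]$ as a polynomial in the five classes of Corollary \ref{points}. Conversely, each of these classes is the image of $[x]$ under a correspondence. This proves the corollary. \qed

\end{document}
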